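\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\calb}{\mathcal B}
\newcommand{\cale}{\mathcal E}
\newcommand{\calg}{\mathcal G}
\newcommand{\calk}{\mathcal K}
\newcommand{\call}{\mathcal L}
\newcommand{\calm}{\mathcal M}
\newcommand{\caln}{\mathcal N}
\newcommand{\calo}{\mathcal O}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aff}{Aff}

\title{On the rationality of Hurwitz spaces of degree six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf 0. Introduction.}
A Hurwitz space parameterizes the curves of genus $g$ presented as simply branched $d$-sheeted coverings of a fixed line $B=\PP^1$. For $d\leq 5$ such coverings are given by equations with free coefficients, and the space is unirational (see \cite{AC,Ca}). Rationality is harder. After division by $PGL_2=\operatorname{Aut}B$ it is known for $d=2$ \cite{BK}, for $d=3$ \cite{SB,Ma1}, and for $d=4$ in about half of the genera \cite{Ma2}. For $d=6$ the strongest published result I know is Gei\ss's theorem \cite{Ge}: the space is unirational when $5\leq g\leq 28$ or $g=30,31,33,35,36,40,45$ (see \cite{ST} for a survey).

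We will prove that {\em the Hurwitz space $H_g$ of degree $6$ coverings of $B$ is rational for every $g\geq 26$}, and that {\em the locus of $6$-gonal curves in $M_g$ is rational for every even $g\geq 236$}. The $6$-gonal locus in odd genus is left open.

The equations of degree $5$ coverings come from a piece of the Lie algebra $E_8$ which has an open orbit with stabilizer $S_5$ \cite{WY}. We replace it by a stack of $E_8$-bundles on an auxiliary line $T$ which has an open point with stabilizer $S_6$. A covering of $B$ then becomes a bundle on $T\times B$, and the branch points become its jumping lines in one ruling. The jumping lines in the other ruling provide rational coordinates. The method of describing bundles on $\PP^1\times\PP^1$ by their jumps is due to Atiyah \cite{At}, and Section $3$ borrows the idea of factorization from \cite{BFG}.

We work over $\CC$ and write $\sim$ for birational equivalence. The space $H_g$ is smooth and irreducible, and its dimension is the number $b=2g+10$ of branch points \cite{Fu}.

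\medskip

{\bf 1. The icosahedral group in $E_8$.}
Let $G$ be the simple group of type $E_8$ and $\g$ its Lie algebra. We start from a theorem of Borovik \cite{Bo} (see also \cite{CG,Lu}):

\medskip

{\em $G$ contains a subgroup $A\simeq A_5$ whose centralizer is a group $S\simeq S_6$.}
\footnote{The normalizer of $A$ is Borovik's maximal subgroup $(A_5\times S_6).2$.}

\medskip

In particular $\g^A=0$. Let $\sigma_p\in A$ have order $p=2,3,5$. The character table of $A_5$ shows that
\[ \dim V^{\sigma_2}+\dim V^{\sigma_3}+\dim V^{\sigma_5}=\dim V+2\dim V^A \]
for any representation $V$. So the dimensions of the centralizers $G^{\sigma_p}$ add up to $248$. By the classification of elements of finite order (\cite{Kac}, Ch.~8), these dimensions are at least $120$, $80$, $48$, and equality determines the centralizers. Thus we are in the following situation:
\[
\begin{array}{c|c|c|c|c}
p & G^{\sigma_p} & \text{eigenspace} & \text{closed orbit} & \text{its dimension}\\ \hline
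2 & Spin_{16}/\mu_2 & \text{half-spinors} & \text{pure spinors} & 28\\
3 & SL_9/\mu_3 & \Lambda^3\CC^9 & Gr(3,9) & 18\\
5 & (SL_5\times SL_5)/\mu_5 & \CC^5\otimes\Lambda^2\CC^5 & \PP^4\times Gr(2,5) & 10
\end{array}
\]
The third column describes, up to duals and the order of the factors, each eigenspace of $\sigma_p$ in $\g$ with eigenvalue $\neq 1$. The fourth gives the orbit of the highest weight line.

Fix a transposition $\tau\in S$.

\medskip

{\bf Lemma 1.} {\em We have $G^{\tau}=(SL_2\times E_7)/\mu_2$, where $SL_2$ is a root subgroup and $\tau=-1\in SL_2$. The projection $G^\tau\to PGL_2$ is injective on $A$ and trivial on the centralizer $S^\tau$ of $\tau$ in $S$.}

\medskip

{\em Proof.} The only other possibility for the centralizer of an involution is $Spin_{16}/\mu_2$. In that case a $3$-cycle commuting with $\tau$ would give an element $\gamma\in SO_{16}$ of order $3$ fixed by the conjugation action of $A$. Then $\gamma-\gamma^{-1}$ would be a non-zero $A$-invariant in $\mathfrak{so}_{16}\subset\g$, which is impossible.

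If the projection were not injective on the simple group $A$, then $A$ would centralize $SL_2$. Hence the image of $A$ is the icosahedral group, and its centralizer in $PGL_2$ is trivial. $\square$

\medskip

Let $T=\PP^1$ with the action of $G^\tau$ through $PGL_2$. The group $A$ acts freely on the complement $T^\circ$ of three orbits $Ax_2$, $Ax_3$, $Ax_5$, and we may assume that $\sigma_p$ generates the stabilizer of $x_p$. Let $u$ be the coordinate on $T/A$ which equals $\infty,0,1$ on these orbits. Choose a local coordinate $z$ at $x_p$ such that $z(\sigma_pt)=\zeta_pz(t)$, where $\zeta_p$ is a root of unity.

Let $O\subset\g$ be the $G$-orbit of a root vector. It is a cone of dimension $58$. For $p=2,3,5$, let $Y_p\subset O$ be the $G^{\sigma_p}$-orbit of a highest weight vector in the $\zeta_p^{-1}$-eigenspace of $\sigma_p$. Put also $Y_1=(T^\circ\times O)/A$. In all four cases $S$ acts on $Y_p$, and
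\[ 1+\dim Y_p=60/p .\]
Let $Z_p$ be the quotient of $Y_p$ by scalars. The action of $S$ on $Z_p$ is faithful, since $S$ has no center and only central elements of $G^{\sigma_p}$ or $G$ act trivially on the respective flag varieties.

\medskip

{\bf 2. Bundles and coverings.}
Equip the trivial $G$-bundle $F_0=T\times G$ with the diagonal action of $A$. Its group of equivariant automorphisms is $S$. The stack of $A$-equivariant $G$-bundles on $T$ is smooth, and we denote by $\calb$ the connected component of $F_0$. Since $H^1(T,\ad F_0)=0$, the bundle $F_0$ forms an open substack of $\calb$, isomorphic to the classifying stack of $S$. A family of equivariant bundles isomorphic to $F_0$ is therefore the same thing as an unramified $S$-covering of the base.

We need a model for a branch point. On $T\times\CC$ consider the extension
\[ 0\to\calo(-1)\to\caln\to\calo(1)\to 0 \]
whose class over $s\in\CC$ is $s$ times that of the Euler sequence. It is $SL_2$-equivariant. Together with the trivial $E_7$-bundle it induces a $G^\tau$-equivariant $G$-bundle $\calk$. For $s=r^2\neq 0$, rescaling the sub-bundle and the quotient by $r^{\mp1}$ identifies $\caln_s$ with $\calo\otimes\CC^2$, and $r\mapsto -r$ changes this identification by $-1$. Thus over $s\neq0$ the bundle $\calk$ is the family of $F_0$'s with monodromy $\tau$. The automorphism group of this family over a punctured disk is $S^\tau$. By Lemma 1, {\em all these automorphisms extend across $s=0$}.

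Denote by $F_1$ the fiber of $\calk$ at $s=0$. We have
\begin{equation} \ad\calk=\Sym^2\caln\oplus\caln^{\oplus 56}\oplus\calo^{\oplus 133}. \label{ad} \end{equation}
Hence $H^1(T,\ad F_1)=H^1(T,\calo(-2))$ is spanned by the Kodaira--Spencer class of $\calk$, and the map $\CC\to\calb$ is smooth. It follows that $\{F_0,F_1\}$ is open in $\calb$ and that $F_1$ is a smooth divisor in it.

\medskip

{\bf Lemma 2.} {\em The complement of $\{F_0,F_1\}$ in $\calb$ has codimension at least $2$.}

\medskip

{\em Proof.} Local equivariant automorphisms of $F_0$ form a parahoric group scheme $\calg$ over $T/A$, and $\calb$ is a component of the stack of $\calg$-torsors \cite{BS,PR}. Heinloth proved (\cite{He}, Theorems 2 and 3) that when the generic fiber of a parahoric group scheme is absolutely simple and simply connected, the stack of its torsors is connected, and its Picard group is an extension of $\ZZ$ by the character groups of the special fibers. Our special fibers are extensions of the semisimple groups $G^{\sigma_p}$ by unipotent groups, and have no characters. So $\operatorname{Pic}\calb=\ZZ$.

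Two distinct prime divisors in the complement of $F_0$ would now satisfy a linear relation. This would give a non-constant invertible function on the classifying stack of $S$, which does not exist. $\square$

\medskip

For a $G$-bundle $\cale$ on $\PP^1\times\PP^1$, call the number
\[ c_2(\ad\cale)/60=-\chi(\ad\cale(-1,-1))/60 \]
its {\em charge}. Suppose that $\cale$ is trivial on the general fiber of a ruling $\pi$. Then $60$ times the charge is the length of the torsion sheaf $R^1\pi_*\ad\cale(-1,-1)$. The charge is thus a sum of local contributions of the {\em jumping} fibers, those on which $\cale$ is non-trivial. We will use two facts.

(i) A jumping fiber contributes at least $58/60$. Indeed, if its splitting type is a dominant coweight $\lambda\neq0$, then on this fiber $h^1(\ad\cale(-1))=\sum_{\alpha>0}\langle\alpha,\lambda\rangle$. This is at least twice the height $29$ of the highest root.

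(ii) The fiber $s=0$ of $\calk$ contributes $1$. Indeed, $R^1\pi_*\caln(-1)$ has length $1$. The sheaf $R^1\pi_*(\Sym^2\caln)(-1)$ is the cokernel of $s^2$ times an isomorphism $H^0(\calo(1))\to H^1(\calo(-3))$, and has length $4$. By (\ref{ad}) the total length is $56+4$.

Now let $\calm$ be the moduli space of $A$-equivariant $G$-bundles $\cale$ on $T\times B$ {\em framed} by an isomorphism $\cale|_{T\times\infty}\simeq F_0$. Framed bundles have no automorphisms, so $\calm$ is an algebraic space. Let $\tilde H^b$ be the variety of $S$-coverings of $B$, not necessarily connected, which have a marked point over $\infty$ and are branched over $b$ finite points with transpositions as local monodromies. It has dimension $b$. The group $S$ acts on both spaces.

\medskip

{\bf Proposition 1.} {\em The space $\calm$ is smooth. A dense open subset of its charge $b$ part maps injectively and $S$-equivariantly to $\tilde H^b$.}

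\medskip

{\em Proof.} A framed bundle is trivial on the general $T\times s$, so $H^2(\ad\cale(0,-k))=0$ for all $k$. For $k=1$ this gives the smoothness of $\calm$. For $k=2$ it gives the smoothness of the map
\[ \calm\times\CC\to\calb,\qquad (\cale,s)\mapsto\cale|_{T\times s}. \]
By Lemma 2 and Sard's theorem, a general $\cale$ defines a map $B\to\calb$ which lands in $\{F_0,F_1\}$ and is transverse to $F_1$. Near a point of intersection with $F_1$, the bundle is induced from $\calk$ by a local coordinate. Its isomorphism class does not depend on this coordinate, since the ratio of two coordinates has a square root. By (ii) there are $b$ such points. Outside them $\cale$ defines a covering, which belongs to $\tilde H^b$.

Two bundles which define the same covering are isomorphic outside the $b$ fibers. Near each fiber the isomorphism becomes an automorphism of $\calk$ over a punctured disk, and therefore it extends. $\square$

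\medskip

{\bf 3. Jumps in the other ruling.}
We first construct local models on $\PP^1\times B$, with coordinates $z,s$. For $c\in\CC$ and $y\in O$, take trivial $G$-bundles over $\{z\neq0\}$ and $\{s\neq c\}$, with trivializing sections $w$ and $v$, and glue them by
\[ w=v\cdot\exp\frac{y}{z(s-c)} .\]
The result is induced from a root subgroup $SL_2$. The corresponding rank $2$ bundle extends across the point $(0,c)$ as the locally free extension $0\to\calo\to V\to I_{(0,c)}\to0$, for which $c_2(V)=1$. We obtain a $G$-bundle $\call(c,y)$ on $\PP^1\times B$, of charge $(4+56)/60=1$. The extension across the point is unique by Hartogs' theorem. It depends algebraically on $(c,y)$, since these pairs form a single orbit of $\CC\times G$.

Given $n$ pairs $(c_j,y_j)$ with distinct $c_j$, let $\call$ be the bundle which coincides with $\call(c_j,y_j)$ outside the lines $s=c_i$, $i\neq j$. The pieces are glued by identifying their sections $v$. Counting the jumps on the lines $s=\mathrm{const}$, we see that $\call$ has charge $n$. The section $v$ trivializes $\call$ on both lines $z=\infty$ and $s=\infty$. If all $y_j\in Y_p$ with $p>1$, the rotation $z\mapsto\zeta_pz$ lifts to $\call$ by $v(z,s)\mapsto v(\zeta_pz,s)\sigma_p$.

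\medskip

{\bf Lemma 3.} {\em Suppose that $n=1$, or that $n<p\in\{2,3,5\}$ and all $y_j\in Y_p$. Then $\call$ has a unique section $w$ over $\{z\neq0\}$ which equals $v$ at $s=\infty$. The germ of $(\call,w)$ along $z=0$ determines the set of pairs $(c_j,y_j)$.}

\medskip

{\em Proof.} For $n=1$ we already have $w$. In the other case, a jumping line $z=\mathrm{const}\neq0$ would produce $p$ such lines by rotation. Then $58p\leq60n\leq60(p-1)$ by (i), which is false. So $\call$ is trivial on every line $z=\mathrm{const}\neq0$, and a section over such a line is determined by its value at $s=\infty$. This gives $w$.

The germ determines the pair $(\call,w)$ globally. It then determines $v$, which on a general line $s=\mathrm{const}$ is the unique section equal to $w$ at $z=\infty$. Thus it determines the rational $G$-valued function $f$ defined by $w=vf$. For every $c\in\CC$ there is at most one $y\in O\cup\{0\}$ such that $\exp(-y/z(s-c))\,f$ is regular at the general point of the line $s=c$. Indeed, the ratio of two such exponentials would be regular in $s$ on the whole of $B$, hence equal to $1$. This $y$ is $y_j$ for $c=c_j$ and $0$ for all other $c$. $\square$

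\medskip

Assume from now on that
\begin{equation} g+5=30e_1+15e_2+10e_3+6e_5,\qquad e_1\geq0,\quad 0\leq e_p<p\ \ (p=2,3,5). \label{e} \end{equation}
Every $g\geq25$ has this form: the residue of $g+5$ modulo $30$ determines $e_2,e_3,e_5$, and the last three terms add up to at most $59$. Put
\[ X=\prod_{p=1,2,3,5}\Sym^{e_p}(\CC\times Y_p),\qquad \dim X=\sum_p 60e_p/p=b .\]

A general point of $X$ defines a modification $\cale$ of the bundle $F_0\times B$ along finitely many lines $x\times B$.

For $p>1$, we form the bundle $\call$ from the $e_p$ given pairs $(c_j,y_j)$ and glue it in along $x_p\times B$, matching $w$ with the unit section of $F_0\times B$. This gluing is $\sigma_p$-equivariant by the uniqueness of $w$.

Each of the $e_1$ points of $\CC\times Y_1$ is represented by a triple $(c,x,y)$. We glue in $\call(c,y)$ along $x\times B$ in the same way, using the local coordinate $z=u-u(x)$.

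Finally, we transport all these modifications by $A$. Since $w=v$ at $s=\infty$, the restriction to $T\times\infty$ remains $F_0$. So $\cale$ is framed, and the action of $S$ on $X$ corresponds to changing the framing. Counting the jumps on the lines $x\times B$, we find that the charge of $\cale$ is $\sum 60e_p/p=b$.

Let $\tilde H_g\subset\tilde H^b$ consist of the connected coverings, so that $\tilde H_g/S\sim H_g$.

\medskip

{\bf Proposition 2.} {\em The varieties $X$ and $\tilde H_g$ are $S$-equivariantly birational.}
\footnote{For $g=1$ the variety $X$ is the product of $\CC$ and the cone over $\PP^4\times Gr(2,5)$. This agrees with the birational model $Gr(2,5)$ of $M_{1,6}$ found in \cite{LP}, since a function with six given simple poles is determined by its residues and an additive constant.}

\medskip

{\em Proof.} The map $X\dashrightarrow\calm$ is injective on a dense open set. Indeed, away from the jumps an isomorphism between two of our bundles is a $G$-valued function, constant along $B$ and equal to $1$ at $s=\infty$. So it is the identity. The jumping lines and the germs $(\call,w)$ of the two bundles then agree, and Lemma 3 applies.

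By Proposition 1, the component of $\calm$ which contains the image has dimension at most $b=\dim X$. Hence $X$ maps birationally onto this component, and then onto a component of $\tilde H^b$. The latter is $S$-invariant, since $X$ is irreducible and the maps are equivariant. The monodromy subgroup of $S$ is constant on a component, and changing the marked point conjugates it. So on our component it is normal. As it contains a transposition, it is all of $S$. Since $H_g$ is irreducible, an $S$-invariant component of $\tilde H_g$ is the whole of $\tilde H_g$. $\square$

\medskip

{\bf 4. Twisted forms.}
It remains to divide by $S$. Let $W$ be the standard $5$-dimensional representation of $S$. Put $L=\CC(\PP W)$ and $K=L^S$. Then $K$ is the function field of the rational variety $\PP(2,3,4,5,6)$. For a quasi-projective $S$-variety $V$, denote by $V'$ the $K$-variety $(V\times\operatorname{Spec}L)/S$. It is the generic fiber of $(V\times\PP W)/S\to\PP W/S$.

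\medskip

{\bf Proposition 3.} {\em The varieties $Z'_1,Z'_2,Z'_3,Z'_5$ are rational over $K$.}

\medskip

{\em Proof.} Let $p=3$ or $5$. Since $H^2(S_6,\mu_p)=0$, the inclusion $S\subset G^{\sigma_p}$ lifts to $SL_9$ or $SL_5\times SL_5$. By Hilbert's Theorem 90, the cocycle $\operatorname{Gal}(L/K)=S\to G^{\sigma_p}(L)$ is trivial. So $Z'_p$ is the split variety $Gr(3,9)$ or $\PP^4\times Gr(2,5)$.

Let $p=1$. The variety $Z'_1$ is fibered over $\mathbb A^1_K-\{0,1\}$ by the function $u$. It is the bundle with fiber $\PP O$ associated with the $G$-torsor $P$ given by the cocycle
\[ \operatorname{Gal}(L(T)/K(u))=A\times S\subset G .\]
Over the completion at $u=0$ or $u=1$, this cocycle restricts to $\langle\sigma_p\rangle\times S\to G^{\sigma_p}$ with $p=3$ or $5$. By the previous case it is cohomologous to $(\sigma_p^i,\gamma)\mapsto\sigma_p^i$. This cocycle takes values in a split torus, and so is trivial. Thus $P$ extends to $\mathbb A^1_K$ with trivial fibers at $0$ and $1$. By the theorem of Raghunathan and Ramanathan \cite{RR}, in characteristic $0$ a torsor over $\mathbb A^1_K$ under a connected reductive $K$-group is pulled back from $K$. Hence $P$ is trivial, and $Z'_1\sim\mathbb A^1_K\times\PP O$ is rational.

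Let $p=2$. A flag variety of a reductive $K$-group is rational once it has a $K$-point, since it then has a big cell. To find a point of $Z'_2$, apply Proposition 2 with $g=10$, when $X=\CC\times Y_2$. We get a rational map from the smooth variety $\tilde H'_{10}$ to the projective variety $Z'_2$. By the Lang--Nishimura lemma \cite{Ni}, the target of such a map has a $K$-point if the source has one.

A $K$-point of $\tilde H'_{10}$ is supplied by any simply branched degree $6$ covering of genus $10$, defined over $K$, whose fiber over $\infty$ is the spectrum of $K_1=L^{S_5}$. Consider the curves
\[ f_0(\xi)s^3+f_1(\xi)s^2+f_2(\xi)s+f_3(\xi)=0,\qquad \deg f_i=6, \]
in $\PP^1\times B$. The general one is smooth, has genus $10$ and is simply branched over $B$. Take for $f_0$ scalar multiples of the minimal polynomials of generators of $K_1/K$. These are Zariski dense among all sextics, so the required covering exists. $\square$

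\medskip

{\bf 5. Formulation and consequences.}
Put $Z=\prod_p\Sym^{e_p}Z_p$ and $e=\sum_pe_p$.

\medskip

{\bf Theorem 1.} {\em The Hurwitz space $H_g$ is rational for all $g\geq26$, and also for $g=7,11,13,15,16,17,19,20,21,22,23$.}

\medskip

{\em Proof.} Over a dense open subset of $Z$, the variety $X$ is an open part of an $S$-equivariant vector bundle of rank $2e$. The action of $S$ on $Z$ is faithful, so equivariant vector bundles descend to an open subset of $Z/S$. Together with Proposition 2 this gives
\[ H_g\sim X/S\sim Z/S\times\CC^{2e},\qquad (Z\times\PP W)/S\sim Z/S\times\CC^4 .\]
Symmetric powers of a rational variety are rational over the same field, because $\Sym^n\mathbb A^r$ is birationally a vector bundle over $\Sym^n\mathbb A^1$. So $Z'=\prod\Sym^{e_p}Z'_p$ is rational over $K$ by Proposition 3. Since $K$ is rational over $\CC$, we conclude that
\begin{equation} Z/S\times\CC^4\ \text{ is rational.} \label{z} \end{equation}
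Thus $H_g$ is rational whenever (\ref{e}) holds with $e\geq2$. These are exactly the genera listed. $\square$

\medskip

For $g\geq11$ a general $6$-gonal curve carries only one pencil of degree $6$ \cite{AC}. The $6$-gonal locus $M^1_{g,6}\subset M_g$ is therefore birational to $H_g/PGL_2$.

\medskip

{\bf Corollary.} {\em For even $g\geq26$ the locus $M^1_{g,6}$ is stably rational.}

\medskip

{\em Proof.} The action of $PGL_2$ on $H_g$ is generically free, and the coverings have no automorphisms. So the universal covering descends to a covering $\pi$ of a conic $C$ over the function field of $H_g/PGL_2$. The line bundle $\det\pi_*\calo$ has odd degree $-(g+5)$. Hence $C$ splits, the torsor $H_g\to H_g/PGL_2$ is generically trivial, and $H_g\sim M^1_{g,6}\times\CC^3$. $\square$

\medskip

To remove the factor $\CC^3$ we use a symmetry of the bundles of Section 3. Away from its jumping lines $x\times B$, such a bundle $\cale$ is pulled back from $T$. There it is canonically isomorphic to $\phi_*\cale$ for any $\phi\in PGL_2$. We may therefore choose a separate $\phi$ for each $A$-orbit of jumping lines, and replace $\cale$ by $\phi_*\cale$ near that orbit. This {\em regluing} acts on unframed bundles, and it is algebraic in families in which the orbits stay distinct.

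Let $g$ be even, so that $e_2=1$. Reglue by $\phi$ at $Ax_2$ and by $\psi$ at all the other jumps. By the proof of Proposition 2, an open subset of $X/S$ is open in the stack of unframed bundles. So we obtain a birational action of $\Gamma=PGL_2\times PGL_2$ on $H_g$. Its restriction to the diagonal is the usual action. The subgroup $\Aff\subset PGL_2$ of maps $s\mapsto\lambda s+\mu$ preserves the framing, and acts on the data of a jump by
\begin{equation} (c_j,y_j)\mapsto(\lambda c_j+\mu,\ \lambda y_j). \label{aff} \end{equation}

{\bf Lemma 4.} {\em If $e_1\geq7$, the action of $\Gamma$ is generically free.}

\medskip

{\em Proof.} Put $m=e_1$ and take a general $\cale$. Let $PGL_2^{m+2}$ act by regluing separately at the $m$ free orbits, at $Ax_2$, and at $Ax_3\cup Ax_5$. By (\ref{aff}) the orbit of $\cale$ has dimension at least $2m+2$, so its stabilizer $\Sigma$ has dimension at most $m+4$. For a given element of $\Sigma$, consider the $h\in PGL_2^m$ which conjugate its first $m$ components to one and the same non-trivial element. They form a set of dimension at most $3+(m-1)$. Since $(m+4)+(m+2)<3m$, a general $h$ does this to no element of $\Sigma$. Replacing $\cale$ by $h\cale$, we see that any $(\phi,\psi)\in\Gamma$ which fixes a general bundle has $\psi=1$.

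Suppose now that $(\phi,1)$ fixes $\cale$. Away from the jumps the isomorphism is given by a rational map $\alpha:T\dashrightarrow G$. At $s=\infty$ it identifies $F_0$ with a modification of $F_0$ which depends only on the pair $(c,y)$ at $x_2$ and on the point $\phi^{-1}(\infty)\in B$. As $F_0$ has finitely many automorphisms, the possible $\alpha$ form a family of dimension at most $1$. This family does not depend on the data at the free orbits.

At a free jump $(c_i,x_i,y_i)$ the map $\alpha$ is regular, and $\Ad\alpha(x_i)$ preserves the line $\CC y_i$. Indeed, this line is the fiber at $s=\infty$ of the unique sub-bundle $\calo(2)\subset\ad\cale|_{x_i\times B}$. For $\alpha\neq1$ this is a non-trivial condition on $(x_i,y_i)$, so two general jumps exclude all $\alpha\neq1$.

Finally, $\alpha=1$ means that $\phi$ preserves the germ $(\call(c,y),w)$ at $x_2$. By the proof of Lemma 3 it then preserves the function $\exp(y/z(s-c))$. Hence $\phi=1$. $\square$

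\medskip

{\bf Theorem 2.} {\em The $6$-gonal locus $M^1_{g,6}$ is rational for all even $g\geq236$.}

\medskip

{\em Proof.} Here $30e_1\geq241-59$, so $e_1\geq7$. By Lemma 4 the generic fiber of $H_g\dashrightarrow H_g/\Gamma$ is a $\Gamma$-torsor over the field $k=\CC(H_g)^\Gamma$. It corresponds to a pair of conics $C_1,C_2$ over $k$, with Brauer classes $q_1,q_2$. Dividing the torsor by the diagonal and by $\Aff\times\Aff$, we get
\[ M^1_{g,6}\sim\Isom(C_1,C_2),\qquad H_g/(\Aff\times\Aff)\sim C_1\times C_2 .\]

The variety $\Isom(C_1,C_2)$ is open in a Severi--Brauer variety of class $q_1+q_2$. By Amitsur's theorem \cite{Am}, the only Brauer classes split by its function field are $0$ and $q_1+q_2$. By the proof of the Corollary, this field splits $q_1$. Thus $q_1=0$ or $q_2=0$, and one of the two conics is $\PP^1$. If $C$ is the other one, then $\Isom(\PP^1,C)$ is an $\Aff$-torsor over $C$. Therefore
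\[ M^1_{g,6}\sim C\times\mathbb A^2\sim C_1\times C_2\times\mathbb A^1 .\]

On the other hand, (\ref{aff}) describes the action of $\Aff\times\Aff$ on the rank $2e$ vector bundle over $Z$. The first factor has a dense orbit in each fiber of the rank $2$ summand which corresponds to $x_2$. The second acts on the complementary summand by homotheties and by translations along one section. The quotient is birationally the projectivization of an $S$-equivariant vector bundle of rank $2e-3$. Hence $C_1\times C_2\sim Z/S\times\CC^{2e-4}$, and $M^1_{g,6}\sim Z/S\times\CC^{2e-3}$ is rational by (\ref{z}). $\square$

\medskip

{\bf 6. Some open questions.}

{\em (a) Odd genus.} For odd $g$ the bundle $\det\pi_*\calo$ has even degree and gives no point on the conic $C$. Our coordinates depend on the choice of the point $\infty\in B$, and we do not know whether $M^1_{g,6}$ is stably rational in this case.

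\medskip

{\em (b) Small genus.} For $g=5,10,25$ we have $e=1$, and the proof of Theorem 1 shows only that $H_g\times\CC^2$ is rational. The genera $g=2,3,4,6,8,9,12,14,18,24$ are not of the form (\ref{e}). They presumably require bundles which are non-trivial on every line $x\times B$.

\medskip

{\em (c) The ground field.} The space $H_g$ is defined over $\mathbb Q$, but the icosahedral action on $T$ is not. Is $H_g$ rational over $\mathbb Q$?

\end{document}
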